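\documentclass{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mA}{\mathbf{A}}
\newcommand{\mI}{\mathbf{I}}
\newcommand{\mL}{\mathbf{L}}
\newcommand{\Kinf}{K^{\mathrm{inf}}}
\newcommand{\on}{\ \mathrm{on}\ }
\newcommand{\term}[1]{\textit{#1}}
\DeclareMathOperator{\Mot}{Mot}
\DeclareMathOperator{\Cyc}{Cyc}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
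\DeclareMathOperator{\colim}{colim}

\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{Acor}{Corollary}
\renewcommand{\theAcor}{A.\arabic{Acor}}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{cons}[equation]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\begin{document}

\title{The Serre--Tate theorem for noncommutative motives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 19D55; Secondary 14A22, 14F30, 14F42.}
\keywords{Localizing motive, cyclotomic spectrum, Serre--Tate theorem,
lifting to characteristic zero.}

\begin{abstract}
Deforming the localizing motive of a smooth scheme along a nilpotent
thickening of the base is equivalent to deforming its topological
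Hochschild homology as a cyclotomic module. As a consequence, after adding
a $p$-torsion motive, the motive of every smooth and proper variety over a
perfect field of characteristic $p$ has a formal lift to characteristic
zero.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The Dundas--Goodwillie--McCarthy theorem~\cite{DGM} says that the change
in algebraic $K$-theory along a nilpotent extension can be read off from
the cyclotomic spectrum $THH$. In the theory of noncommutative motives,
$K$-theory supplies the morphisms. The theorem is then a statement about
deforming maps between motives that have already been deformed. It does
not say which deformations of the motives themselves exist.

Over a perfect field of characteristic $p$, the cyclotomic spectrum of a
variety resembles the Dieudonn\'e module of an abelian variety.
Hesselholt~\cite{Hesselholt} used its Tate fixed points $TP$ to express the
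zeta function, and Blumberg--Mandell~\cite{BM} proved that $TP$ of a smooth
and proper dg category is finite and satisfies the K\"unneth formula. For
abelian varieties, the $p$-adic invariant does more than provide a
cohomology theory. By the theorem of Serre and Tate~\cite{Katz}, deforming
an abelian scheme is the same as deforming its $p$-divisible group.

We prove the corresponding theorem for the motives of all smooth schemes.
For a commutative ring $R$, let $\Mot(R)$ be the category of localizing
motives, the target of the universal finitary localizing invariant $U$ of
$R$-linear categories~\cite{BGT,CT}. Let $\Mot^{\geq0}(R)$ be the
subcategory generated under colimits and extensions by the motives of
smooth affine $R$-schemes, and let $\Mot^{+}(R)$ be the union of its
shifts. This is a thick tensor subcategory. It contains the motive of every
smooth $R$-scheme of finite presentation, and of every semiorthogonal
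component of its category of perfect complexes. Let $\Cyc^{+}(R)$ be the
category of bounded below $THH(R)$-modules in cyclotomic spectra.

\begin{main}[Serre--Tate Theorem]\label{main:ST}
Let $R\to R'$ be a surjection of commutative rings with nilpotent kernel.
Then
\[
\xymatrix{
\Mot^{+}(R)\ar[r]^-{THH}\ar[d]&\Cyc^{+}(R)\ar[d]\\
\Mot^{+}(R')\ar[r]^-{THH}&\Cyc^{+}(R')
}
\]
is a pullback square of symmetric monoidal $\infty$-categories.
\end{main}

There is no hypothesis on the characteristic, on the dimension, or on
divided powers. The motivic counterpart of being smooth and proper is being
dualizable, and since the square is monoidal, we get the following
criterion.

\begin{Acor}\label{cor:criterion}
Let $X$ be a smooth and proper $R'$-scheme. Then $U(X)$ lifts to a
dualizable motive over $R$ if and only if $THH(X)$ lifts to a dualizable
cyclotomic $THH(R)$-module. Every such lift of $THH(X)$ comes from a
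dualizable lift of $U(X)$, which is unique in $\Mot^{+}(R)$.
\end{Acor}

The condition is not automatic: Mathew's proof of the noncommutative
Deligne--Illusie theorem~\cite{Mathew} derives degeneration from a lift of
$THH$ over $W_{2}(k)$. On the other hand, Serre and Tate deduced from their
theorem that ordinary abelian varieties lift to the Witt vectors, and their
argument now applies to every ordinary variety.

\begin{Acor}\label{cor:ordinary}
Let $X$ be a smooth and proper variety over an algebraically closed field
$k$ of characteristic $p$, ordinary in the sense of Bloch--Kato. Then
$U(X)$ lifts to a compatible system of dualizable motives over the rings
$W_{n}(k)$.
\end{Acor}

Our main application concerns arbitrary varieties. Serre~\cite{Serre}
showed that a smooth projective variety need not lift to characteristic
zero, and van Dobben de Bruyn~\cite{vDdB} constructed one that is not even
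dominated by a variety that lifts. Over $\overline{\bF}_{p}$, the Tate
conjecture predicts that every numerical motive is a summand of a sum of
twists of motives of liftable varieties, but this is not known. For
localizing motives and formal lifts we prove an unconditional statement.

\begin{main}\label{main:lift}
Let $k$ be a perfect field of characteristic $p>0$, let $\cO$ be the
$p$-adic completion of $W(k)[p^{1/p^{\infty}}]$, and let $X$ be a smooth
and proper variety over $k$. There exist a dualizable motive $T$ over $k$,
killed by $p^{2}$, and a compatible system of dualizable motives $N_{n}$
over the rings $\cO/p^{n}$, whose special fiber is $U(X)\oplus T$. If the
sum of the Hodge numbers of $X$ equals the sum of its Betti numbers, we can
take $T=0$.
\end{main}

In particular, the motive of $X$ always lifts up to isogeny. Under the last
hypothesis we can also prescribe the Frobenius of the lift arbitrarily in a
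neighborhood of a constant matrix (Remark~\ref{rem:freedom}). No analogue
of Griffiths transversality constrains the choice.

For motives of smooth and proper schemes, the part of
Theorem~\ref{main:ST} that concerns morphisms is the
Dundas--Goodwillie--McCarthy theorem. It underlies the work of
Bloch--Esnault--Kerz~\cite{BEK} and
Antieau--Mathew--Morrow--Nikolaus~\cite{AMMN} on deforming $K$-theory
classes. The existence of the deformed objects appears to be new. To
construct them, we cut a motive into an $\bA^{1}$-invariant part and a
complementary part. The first does not see nilpotents, as in motivic
homotopy theory~\cite{MV}. The second is determined by $THH$. The link
between the second part and cyclotomic spectra is due to
Efimov~\cite{EfimovRigidity}, who showed that $\bA^{1}$-localization of
motives is smashing and that objects of its kernel corepresent $TR$ and
$TC$ on connective rings. We also take from~\cite{EfimovLimits,
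EfimovRigidity} the method of computing maps of motives by trace-class
functors; we prove the instance that we use.

Two of the intermediate results may be useful elsewhere:
\begin{itemize}
\item An equivalence between $\Cyc^{+}(R)$ and the kernel of
$\bA^{1}$-localization on $\Mot^{+}(R)$. (See Theorem~\ref{thm:nil}.)
\item A dualizable motive over $k$ whose $TP$ vanishes and whose Hochschild
homology does not. The motive $T$ of Theorem~\ref{main:lift} is a finite
sum of shifts of it. (See Section~\ref{sec:torsion}.)
\end{itemize}

The lifts in Theorem~\ref{main:lift} are formal, and they are motives. We
do not claim that they algebraize over $\cO$, or that they are the motives
of smooth and proper categories. The restriction to motives generated by
smooth schemes is essential to the proof of Theorem~\ref{main:ST}, since
the universal $\bA^{1}$-invariant localizing invariant is in general not
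truncating~\cite{EfimovRigidity}.

\section{Motives and cyclotomic modules}\label{sec:conv}

This section fixes notation and collects the results that we quote. All
categories are $\infty$-categories, tensor products are derived, and
$\Hom$ denotes the mapping spectrum. A \term{derived scheme} is a
quasi-compact quasi-separated derived $R$-scheme. A \term{nilpotent
extension} is a map of connective rings that is surjective on $\pi_{0}$
with nilpotent kernel.

The category $\Mot(R)$ is stable and presentably symmetric monoidal, and
$U$ is symmetric monoidal. The unit $\one=U(R)$ is compact, and
$K(N):=\Hom(\one,N)$ extends nonconnective $K$-theory~\cite{BGT,CT,HSS}. We
write $U(Z)$ and $U(Z\on Y)$ for the motives of the categories of perfect
complexes on $Z$ and of those supported on a closed subset $Y$. Let
$\cS(R)$ be the localizing subcategory generated by the motives of smooth
affine $R$-schemes. It is closed under tensor products.

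Let $\Cyc(R)$ be the category of $THH(R)$-modules in the integral
cyclotomic spectra of Nikolaus--Scholze~\cite{NS}. By the K\"unneth theorem
for $THH$~\cite{BM}, we have a colimit preserving symmetric monoidal
functor $THH\colon\Mot(R)\to\Cyc(R)$. We put $TC(M)=\Hom(THH(R),M)$ and
\[
\Phi(N,Y)=\fib\bigl(\Hom(N,Y)\to\Hom(THH(N),THH(Y))\bigr).
\]
Then $\Kinf(Y):=\Phi(\one,Y)$ is the fiber of the cyclotomic trace, and
$\Phi$ turns colimits in its first variable into limits. For a ring map
$R\to R'$, extension and restriction of scalars are adjoint functors, both
on motives and on cyclotomic modules, and they commute with $THH$. We write
$N_{R'}$ for the extension of $N$; its restriction is $N\otimes U(R')$.

\begin{thm}\label{thm:quoted}
\begin{enumerate}
\item[(i)] {\rm(\cite{DGM,LT})} The invariants $\Kinf$ and $KH$ take
nilpotent extensions of connective $\bZ$-algebras to equivalences.
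\item[(ii)] {\rm(\cite[\S2]{CMM})} For each prime $p$, the functor
$TC(-)/p$ on connective cyclotomic spectra takes $(-1)$-connective values
and preserves colimits.
\end{enumerate}
\end{thm}

\begin{cons}\label{cons:L}
Write $U(R[x])=\one\oplus\mA$, using the augmentation $x\mapsto0$. Let
$\mL=|U(\Delta^{\bullet}_{R})|$, where $\Delta^{n}_{R}$ is the algebraic
$n$-simplex, and let $\mI$ be the fiber of the unit $\one\to\mL$. We call a
motive $N$ \term{nil} if $N\otimes\mL=0$.
\end{cons}

The motives $\mA$, $\mL$ and $\Sigma\mI$ lie in $\Mot^{\geq0}(R)$, and they
are compatible with extension of scalars. The usual simplicial homotopy
gives $\mA\otimes\mL=0$. Since $\Sigma\mI$ is a geometric realization of
sums of positive tensor powers of $\mA$, the motive $\mI$ is nil. By
definition $K(U(Z)\otimes\mL)=KH(Z)$. Finally,
\[
THH(\mL)=0,
\]
because this is a connective ring whose $\pi_{0}$ is the coequalizer of the
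evaluations $R[x]\to R$ at $0$ and at $1$.

\begin{prop}\label{prop:projective}
For a connective object $M$ of $\Cyc(R)$, there is a map to $M$ from a sum
of copies of $THH(\mA)$ that is surjective on $\pi_{0}$.
\end{prop}

\begin{proof}
The module $THH(\mA)$ is induced from the reduced $THH$ of $\bS[x]$, which
corepresents integral $TR$ on bounded below cyclotomic
spectra~\cite{McCandless}. Evaluation on $x$ is the projection
$TR(M)\to M$. This map is the limit of a tower over $M$ whose successive
fibers are the connective spectra $M_{hC_{j}}$ for $j\geq2$, so it is
surjective on $\pi_{0}$.
\end{proof}

This property of $TR$ is also the basis of the cyclotomic $t$-structure of
Antieau--Nikolaus~\cite{AN}.

\section{A gluing argument (Proof of Theorem~\ref{main:ST})}\label{sec:glue}

In this section we prove Theorem~\ref{main:ST}, assuming two lemmas whose
proofs occupy the next two sections. The argument uses the class of motives
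that can serve as coefficients in the Dundas--Goodwillie--McCarthy theorem.

\begin{defn}
A motive $Y$ is \term{tame} if
\[
\Kinf(Y\otimes U(Z)\otimes U(S))\to\Kinf(Y\otimes U(Z)\otimes U(S'))
\]
is an equivalence for every derived scheme $Z$ and every nilpotent
extension $S\to S'$ of discrete commutative $R$-algebras.
\end{defn}

\begin{lem}\label{lem:maps}
Let $N$ be in $\cS(R)$ and let $Y$ be any motive.
\begin{enumerate}
\item[(i)] If $\Kinf(Y\otimes U(Z))=0$ for every derived scheme $Z$, then
$\Phi(N,Y)=0$.
\item[(ii)] If $Y$ is tame and $N$ is nil, then $\Phi(N,Y)=0$.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:conn}
Let $S\to S'$ be a nilpotent extension of discrete commutative rings and
let $M\in\Cyc(S)$ be $n$-connective. Then the fiber of
$TC(M)\to TC(M_{S'})$ is $(n-1)$-connective.
\end{lem}

A \term{cell motive} is the colimit of a sequence
$0=Y_{-1}\to Y_{0}\to Y_{1}\to\cdots$ in which $Y_{n}/Y_{n-1}$ is a sum of
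copies of $\Sigma^{n}\mA$. Cell motives are nil, they lie in
$\Mot^{\geq0}(R)$, and any sum of cell motives is a cell motive.

\begin{prop}\label{prop:tame}
The tame motives form a thick subcategory. It contains the motives of
derived schemes, the motives $N\otimes\mL$ for $N\in\cS(R)$, and the cell
motives.
\end{prop}

\begin{proof}
Thickness is clear. Derived schemes have tame motives by
Theorem~\ref{thm:quoted}(i) and Zariski descent. Because $THH(\mL)=0$, we
have $\Kinf(N\otimes\mL\otimes-)=K(N\otimes\mL\otimes-)$, which preserves
colimits in $N$. So for the second assertion we may assume that $N$ is the
motive of a smooth affine scheme, and then Theorem~\ref{thm:quoted}(i) for
$KH$ applies.

A sum of copies of $\mA$ is a retract of the motive of the commutative ring
obtained by adjoining a unit to a direct sum of copies of $R[x]$. Hence the
stages $Y_{n}$ of a cell motive $Y$ are tame. Fix $Z$ and $S\to S'$. The
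relative $K$-theory of $S\to S'$ with coefficients in $Y\otimes U(Z)$ is
the colimit of those with coefficients in $Y_{n}\otimes U(Z)$. The same
holds for relative $TC$ by Lemma~\ref{lem:conn}, since $THH(Y/Y_{n})$ is
$(n+1)$-connective and $THH(Z)$ is bounded below. So $Y$ is tame.
\end{proof}

\begin{thm}\label{thm:nil}
Every object of $\Mot^{+}(R)$ is tame, and $THH$ restricts to an
equivalence from the nil objects of $\Mot^{+}(R)$ to $\Cyc^{+}(R)$.
\end{thm}

\begin{proof}
We first realize a connective $M\in\Cyc(R)$ as $THH$ of a cell motive.
Suppose that we have $Y_{n-1}$ and a map $THH(Y_{n-1})\to M$ with
$n$-connective cofiber $M_{n}$. By Proposition~\ref{prop:projective}, there
is a map $\bigoplus\Sigma^{n}THH(\mA)\to M_{n}$ that is surjective on
$\pi_{n}$. By Lemma~\ref{lem:maps}(ii), its composite with
$M_{n}\to\Sigma THH(Y_{n-1})$ comes from a map of motives
$\bigoplus\Sigma^{n-1}\mA\to Y_{n-1}$. Let $Y_{n}$ be the cofiber. We get
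a map $THH(Y_{n})\to M$ with $(n+1)$-connective cofiber, and in the colimit
an equivalence.

Now consider the class of tame $N\in\cS(R)$ with $THH(N)$ connective. It
contains the motives of smooth affine schemes, and it is closed under
cofibers and extensions. For $N$ in this class, $N\otimes\mI$ is tame by
Proposition~\ref{prop:tame}, is nil, and has the same $THH$ as $N$. By the
first paragraph and Lemma~\ref{lem:maps}(ii), it is equivalent to a cell
motive. If $N$ is a sum of members of the class, then $N\otimes\mI$ is
therefore a cell motive and $N\otimes\mL$ is tame, so $N$ is tame. The
class is thus closed under colimits and contains $\Mot^{\geq0}(R)$. Full
faithfulness now follows from Lemma~\ref{lem:maps}(ii), and essential
surjectivity from the first paragraph.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:ST}]
Let $F$ be the exact symmetric monoidal functor from $\Mot^{+}(R)$ to the
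pullback, and let $J=\fib(\one\to U(R'))$. For $N$ and $Y$ in
$\Mot^{+}(R)$, adjunction identifies the fiber of
$\Hom(N,Y)\to\Hom(FN,FY)$ with $\Phi(N,Y\otimes J)$. Since $Y$ is tame,
$Y\otimes J$ satisfies the hypothesis of Lemma~\ref{lem:maps}(i). So $F$ is
fully faithful, and its image is closed under extensions.

An object of the pullback is a pair $(N',M)$ together with an equivalence
$THH(N')\simeq M_{R'}$. Tensoring it with $F(\mI)\to F(\one)\to F(\mL)$
gives a cofiber sequence
\[
(N'\otimes\mI,M)\to(N',M)\to(N'\otimes\mL,0),
\]
and it suffices to show that the outer terms are in the image of $F$.

By Theorem~\ref{thm:nil}, there is a nil $Y\in\Mot^{+}(R)$ with
$THH(Y)\simeq M$. By the same theorem over $R'$, the resulting equivalence
$THH(Y_{R'})\simeq THH(N'\otimes\mI)$ comes from an equivalence
$Y_{R'}\simeq N'\otimes\mI$. So the left term is $FY$.

For the right term, note that full faithfulness of $F$ makes extension of
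scalars fully faithful on the objects of $\Mot^{+}(R)$ with vanishing
$THH$. It also preserves colimits. Hence the image of
\[
\{Y\in\Mot^{\geq0}(R)\mid THH(Y)=0\}
\]
in $\Mot(R')$ is closed under colimits and extensions. It contains
$U(V')\otimes\mL$ for every smooth affine $R'$-scheme $V'$, because $V'$
lifts to a smooth affine $R$-scheme. It therefore contains $N'\otimes\mL$
for all $N'\in\Mot^{\geq0}(R')$. Shifting finishes the proof.
\end{proof}

Corollary~\ref{cor:criterion} follows, because $U(X)$ is its own dual and
an object of a pullback of symmetric monoidal categories is dualizable
when its components are.

\section{Maps out of the motive of a smooth scheme (Proof of
Lemma~\ref{lem:maps})}\label{sec:maps}

We write generators of $\cS(R)$ as sequential colimits whose transition
maps are given by kernels on derived schemes. We use the following form of
the notion of a trace-class map.

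\begin{defn}
A map of motives $g\colon N\to N'$ is \term{traced through} $E$ if there
are maps $c\colon\one\to E\otimes N'$ and $e\colon N\otimes E\to\one$ with
$g\simeq(e\otimes N')\circ(N\otimes c)$.
\end{defn}

If $g_{i}$ is traced through $E_{i}$, then $g_{1}\otimes g_{2}$ is traced
through $E_{1}\otimes E_{2}$. Since $THH$ is symmetric monoidal, a map $g$
traced through $E$ induces on $\Phi$ the composite
\begin{multline}\label{eq:factor}
\Phi(N',Y)\to\Phi(E\otimes N',E\otimes Y)\xrightarrow{c^{*}}
\Kinf(E\otimes Y)\\
\to\Phi(N,N\otimes E\otimes Y)\xrightarrow{e_{*}}\Phi(N,Y).
\end{multline}

Let $P$ be a projective space over $R$, let $f_{1},\dots,f_{r}$ be
homogeneous polynomials, and let $Z\subset P$ be their zero set. Let
$Z_{n}$ be the derived zero scheme of $f_{1}^{n},\dots,f_{r}^{n}$. For $V$
equal to $\Spec R$ or to some $Z_{l}$, let $\cC_{n}(V)$ be the category of
quasi-coherent complexes on $V\times Z_{n}$ whose pushforward to
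$V\times P$ is perfect. Write $\cC_{n}=\cC_{n}(\Spec R)$.

\begin{prop}\label{prop:colim}
Pushforward gives an equivalence
\[
\colim_{n}\cC_{n}(V)\simeq\Perf(V\times P\on V\times Z).
\]
\end{prop}

\begin{proof}
The image contains the restrictions to $V\times Z_{1}$ of perfect
complexes, and these generate the target. So it suffices to prove full
faithfulness. This is a Zariski local question, so we may replace
$V\times P$ by $\Spec S$, where $S$ has bounded homotopy groups and the
$f_{i}$ define a map $\Lambda=\bZ[x_{1},\dots,x_{r}]\to S$. Put
$\Lambda_{n}=\Lambda/(x_{1}^{n},\dots,x_{r}^{n})$. For objects $G$ and $G'$
at stage $n$, the mapping spectrum at stage $m\geq n$ is
\[
\Hom_{\Lambda_{n}\otimes_{\Lambda}\Lambda_{n}}
\bigl(\Lambda_{n}\otimes_{\Lambda_{m}}\Lambda_{n},\Hom_{S}(G,G')\bigr).
\]
As $\Hom_{S}(G,G')$ is bounded above, it is enough to see that
$\Lambda_{n}\otimes_{\Lambda}\Lambda_{n}\to
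\{\Lambda_{n}\otimes_{\Lambda_{m}}\Lambda_{n}\}_{m}$ is a pro-isomorphism
on each homotopy group. By the K\"unneth formula we may take $r=1$. For
$m\geq2n$, the periodic resolution shows that
$\Tor^{\Lambda_{m}}_{i}(\Lambda_{n},\Lambda_{n})\cong\Lambda_{n}$ for all
$i\geq0$. These groups agree with $\Tor^{\Lambda}_{i}$ for $i\leq1$, and
the transition map from $m+n$ to $m$ is zero for $i\geq2$.
\end{proof}

\begin{prop}\label{prop:traced}
For each $n$ and all large $m$, the map $U(\cC_{n})\to U(\cC_{m})$ is
traced through $U(Z_{n})$.
\end{prop}

\begin{proof}
The category $\Perf(Z_{n})$ is generated by pullbacks from $P$. By the
projection formula, $(G,G')\mapsto R\Gamma(Z_{n},G\otimes G')$ therefore
defines a functor $e\colon\cC_{n}\otimes\Perf(Z_{n})\to\Perf(R)$.

The structure sheaf of the diagonal of $Z_{n}$ lies in $\cC_{n}(Z_{n})$,
because its pushforward is the structure sheaf of a section of the smooth
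map $Z_{n}\times P\to Z_{n}$. By Proposition~\ref{prop:colim}, the external
products $\Perf(Z_{n})\otimes\cC_{m}\to\cC_{m}(Z_{n})$ induce an
equivalence on colimits over $m$. So for large $m$, the structure sheaf of
the graph of $Z_{n}\to Z_{m}$ comes from an object $c$ of
$\Perf(Z_{n})\otimes\cC_{m}$. The functor $\cC_{n}\to\cC_{m}$ formed from
$c$ and $e$ is the integral transform with this kernel, which is
pushforward.
\end{proof}

\begin{prop}\label{prop:gen}
The motives $U(P\on Z)$ generate $\cS(R)$ as a localizing subcategory.
\end{prop}

\begin{proof}
They lie in $\cS(R)$ by localization and Zariski descent. Conversely, let
$V\subset\bA^{d}$ be a smooth closed subscheme, and let $H\subset\bP^{d}$
be the hyperplane at infinity. The cofiber of
$U(\bP^{d}\on H)\to U(\bP^{d}\on V\cup H)$ is $U(\bA^{d}\on V)$, so it
suffices to show that pushforward $\Perf(V)\to\Perf(\bA^{d}\on V)$ has a
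retraction. By base change we may assume that $R$ is noetherian. The target
is unchanged when we complete $\bA^{d}$ along $V$~\cite[2.6.3]{TT}, and the
completion retracts onto $V$ by smoothness. Pushforward along this
retraction takes values in $\Perf(V)$, since the structure sheaf of $V$
generates $\Perf(\bA^{d}\on V)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:maps}]
For (i), we may assume that $N=U(P\on Z)=\colim U(\cC_{n})$. Then
$\Phi(N,Y)=\lim\Phi(U(\cC_{n}),Y)$, and this tower is pro-zero by
Proposition~\ref{prop:traced} and~\eqref{eq:factor}.

For (ii), we have $N\simeq N\otimes\mI$, which lies in the localizing
subcategory generated by $\cS(R)\otimes\mA$. So we may assume that
$N=U(P\on Z)\otimes\mA$. Let $\cD_{n}$ denote the categories $\cC_{n}$ for
the origin in $\bP^{1}$, whose thickenings are $\Spec R[y]/y^{n}$. Write
\[
U(\cD_{n})=\one\oplus D_{n},\qquad U(R[y]/y^{n})=\one\oplus E_{n},
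\]
where $D_{n}$ is the fiber of the map induced by the forgetful functor
$\cD_{n}\to\Perf(R)$ and $E_{n}$ is the fiber of the augmentation. The
motive $U(\bP^{1})$ is the sum of two copies of $\one$, generated by the
structure sheaves of $\bP^{1}$ and of the origin. The localization sequence
for $\bA^{1}\subset\bP^{1}$ therefore gives $\mA\simeq\Sigma\colim D_{n}$.

Pairing with the summand $\one$ of $U(R[y]/y^{n})$ is the forgetful map,
which vanishes on $D_{n}$. Hence $D_{n}\to D_{m}$ is traced through $E_{n}$
for large $m$, and
\[
U(\cC_{n})\otimes D_{n}\to U(\cC_{m})\otimes D_{m}
\]
is traced through $U(Z_{n})\otimes E_{n}$. Tameness says that
$\Kinf(U(Z_{n})\otimes E_{n}\otimes Y)=0$, and we conclude as in~(i).
\end{proof}

\section{Connectivity of relative $TC$ (Proof of
Lemma~\ref{lem:conn})}\label{sec:conn}

After profinite completion the lemma is contained in
Theorem~\ref{thm:quoted}(ii). What remains is a version with coefficients
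of Goodwillie's theorem on periodic homology~\cite{Goodwillie}, and we
follow his argument.

By induction, we may assume that the kernel $J$ of $S\to S'$ has square
zero. Let $V$ be the fiber of $M\to M_{S'}$, which is $n$-connective. By
\cite{NS}, $TC(V)$ is the fiber of a map from $V^{h\bT}$ to a profinitely
complete spectrum. So there is a fiber sequence
\[
\Hom(\bQ,V)^{h\bT}\to TC(V)\to\prod_{p}TC(V)^{\wedge}_{p}.
\]
The last term is $(n-1)$-connective, and so is $\Hom(\bQ,V)$. By the norm
sequence, it suffices to show that $\Hom(\bQ,V)^{t\bT}=0$.

The filtration $S\supset J\supset0$ induces a multiplicative
$\bT$-equivariant filtration $F^{*}$ on $THH(S)$, and
$V=M\otimes_{THH(S)}F^{1}$. The spectrum $F^{j}$ is $(j-1)$-connective,
because it vanishes in simplicial degrees below $j-1$. The Tate
construction commutes with the limit of a tower whose fibers have
connectivity tending to infinity. So it suffices to treat
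$M\otimes_{THH(S)}F^{j}/F^{j+1}$ in place of $V$, for $j\geq1$.

The quotient $F^{j}/F^{j+1}$ is the weight $j$ part of $THH(G)$ for the
graded ring $G=S'\oplus J$. The $S'$-algebra map $G\to G[x]$ that
multiplies the weight $i$ part by $x^{i}$ is split by $x\mapsto1$, and the
weight $j$ part of $THH(\bS[x])$ is $\bS\otimes(\bT/C_{j})_{+}$. It follows
that $F^{j}/F^{j+1}$ is a retract of
$(F^{j}/F^{j+1})\otimes(\bT/C_{j})_{+}$ as an equivariant $THH(S')$-module.
Thus $Q=\Hom(\bQ,M\otimes_{THH(S)}F^{j}/F^{j+1})$ is a retract of
$Q\otimes(\bT/C_{j})_{+}$, and $Q^{t\bT}$ is a retract of
$\Sigma Q^{tC_{j}}$. This vanishes because $Q$ is rational. \qed

\section{Frobenius modules}\label{sec:frob}

Theorem~\ref{main:ST} reduces Theorem~\ref{main:lift} to a question about
cyclotomic modules. In this section we use the Blumberg--Mandell theorem to
turn that question into linear algebra. The objects that appear are a
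spectral form of $F$-gauges~\cite{Bhatt}.

From now on $k$ and $\cO$ are as in Theorem~\ref{main:lift}, and $W=W(k)$.
For a ring $S$, we take $TC^{-}(S)=THH(S)^{h\bT}$ and $TP(S)$ to be
$p$-completed. There are two ring maps
$\mathrm{can},\varphi\colon TC^{-}(S)\to TP(S)$.

\begin{defn}
A \term{Frobenius module} over $S$ is a perfect $TC^{-}(S)$-module $P$
together with an equivalence $\varphi^{*}P\simeq\mathrm{can}^{*}P$ of
$TP(S)$-modules. They form a stable symmetric monoidal category $\cF(S)$ in
which every object is dualizable.
\end{defn}

When $p$ is nilpotent in $S$, the module $M=P\otimes_{TC^{-}(S)}THH(S)$ is
cyclotomic, with Frobenius
\[
M\to\varphi^{*}P\otimes_{TP(S)}THH(S)^{tC_{p}}\simeq
\mathrm{can}^{*}P\otimes_{TP(S)}THH(S)^{tC_{p}}\simeq M^{tC_{p}}.
\]
This defines an exact symmetric monoidal functor $\cF(S)\to\Cyc^{+}(S)$,
natural in $S$.

Write $B=TC^{-}(\cO)$ and $B_{k}=TC^{-}(k)$. The ring
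$A=A_{\mathrm{inf}}(\cO)$ is the $(p,z)$-adic completion of
$W[z^{1/p^{\infty}}]$, with $\varphi(z)=z^{p}$, and $\cO=A/\xi$ for
$\xi=p-z$. By Bhatt--Morrow--Scholze~\cite[\S6]{BMS}, there are generators
$u$ and $t$, of degrees $2$ and $-2$, with
\[
\pi_{*}B=A[u,t]/(ut-\xi),\quad TP(\cO)=B[1/t],\quad
\varphi(u)=t^{-1},\quad\varphi(t)=\varphi(\xi)t.
\]
In particular, $\varphi$ induces an equivalence $B[1/u]\simeq TP(\cO)$. We
use the images of $u$ and $t$ in $B_{k}$, for which the same formulas hold
with $W$ and $p$ in place of $A$ and $\xi$. Over $\cO$ or $k$, a Frobenius
structure on $P$ is thus a semilinear equivalence $P[1/u]\simeq P[1/t]$.

\begin{prop}\label{prop:BM}
Let $N$ be a dualizable motive over $k$.
\begin{enumerate}
\item[(i)] $THH(N)$ comes from a Frobenius module $P(N)=THH(N)^{h\bT}$. The
functor $P$ is symmetric monoidal, and
$P(N)/(u,t)\simeq HH(N/k)$ and $P(N)[1/t]/p\simeq HP(N/k)$.
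\item[(ii)] If $N=U(X)$, where the Hodge numbers and the Betti numbers of
$X$ have the same sum, then $P(N)$ is a finite sum of shifts of $B_{k}$.
\end{enumerate}
\end{prop}

\begin{proof}
In the form given by Antieau--Mathew--Nikolaus~\cite[Theorem~1.3]{AMN}, the
Blumberg--Mandell theorem says that every dualizable $THH(k)$-module with
$\bT$-action lies in the thick subcategory generated by the unit. So $P(N)$
is perfect, $THH(N)=P(N)\otimes_{B_{k}}THH(k)$, and $P$ is symmetric
monoidal. The cyclotomic Frobenius amounts to a monoidal transformation
$\varphi^{*}P\to\mathrm{can}^{*}P$, which is invertible because all the
objects are dualizable. The two identifications are in~\cite{AMN}
and~\cite[\S2]{Mathew}.

For (ii), write $P=P(N)$ and let $b$ be the common sum. The rank of $TP(X)$
over $TP(k)$ is $b$, by the comparison with crystalline
cohomology~\cite{BMS}, so $P[1/u]$ has rank $b$. Hence $(P/t)[1/u]$ has
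dimension at least $b$ over $k[u^{\pm1}]$. The
Hochschild--Kostant--Rosenberg spectral sequence shows that $P/(u,t)$ has
dimension at most $b$. It follows that $\pi_{*}(P/t)$ is free of rank $b$
over $k[u]$, and that $\pi_{*}P[1/u]$ has no $p$-torsion. The $t$-Bockstein
spectral sequence of $P$ therefore degenerates after inverting $u$, and so
it degenerates. A basis of $\pi_{*}(P/t)$ then lifts to $\pi_{*}P$, where
it is a basis because $P$ is $t$-complete.
\end{proof}

\begin{defn}
A perfect module $D$ over $B$ or $B_{k}$ is \term{punctual} if
$D[1/u]=D[1/t]=0$.
\end{defn}

The punctual modules form the thick subcategory generated by
$\delta_{\cO}=B/(u,t)\simeq\cO$ or by $\delta=B_{k}/(u,t)\simeq k$,
respectively. A punctual module has a unique Frobenius structure, and every
module map between it and a Frobenius module is a map of Frobenius modules.

\begin{prop}\label{prop:nak}
A perfect $B$-module $P$ is punctual if $P\otimes_{B}B_{k}$ is.
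\end{prop}

\begin{proof}
The module $P[1/t]/\xi$ is perfect over the ring
$\cO^{t\bT}=B[1/t]/\xi$. Since $\cO$ is a valuation ring, its homotopy
groups are finitely presented $\cO$-modules. Their reductions to $k$ vanish
by the universal coefficient sequence, so they vanish. As $P[1/t]$ is
$\xi$-complete, it is zero. The same argument applies to $P[1/u]$, using
the equivalence $B[1/u]\simeq B[1/t]$.
\end{proof}

\begin{cons}\label{cons:free}
Let $M$ be a \term{free} Frobenius module over $k$, that is, one with a
$B_{k}$-basis $e_{i}$. Let $e_{i}$ have degree $2m_{i}$ or $2m_{i}+1$. The
Frobenius is given by
\[
e_{j}\mapsto\sum_{i}g_{ij}t^{m_{i}-m_{j}}e_{i},
\]
where $g$ is an invertible matrix over $W$ that preserves parity. Let
$\tilde g$ be a parity preserving matrix over $A$ that is congruent to $g$
modulo $z^{1/p^{r}}$ for some $r\geq0$; for example, $\tilde g=g$. The same
formula with $\tilde g$ in place of $g$ defines a Frobenius module
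$M(\tilde g)$ over $\cO$ whose reduction is $M$.
\end{cons}

\section{A modification argument (Proof of
Theorem~\ref{main:lift})}\label{sec:lift}

Free Frobenius modules lift by Construction~\ref{cons:free}. We reach the
others by attaching punctual modules. An attaching map need not lift, but
it does lift at the cost of an extra summand in the special fiber. To apply
Theorem~\ref{main:ST}, we need these summands to come from motives. The
following lemma, proved in Section~\ref{sec:torsion}, provides them.

\begin{lem}\label{lem:torsion}
There is a dualizable object $T_{0}$ of $\Mot^{+}(k)$, killed by $p^{2}$,
such that $Q=P(T_{0})$ is nonzero and is the reduction of a punctual
$B$-module $\widetilde Q$.
\end{lem}

A second point is that the kernel of $\cO/p^{n}\to k$ is not nilpotent. We
use instead the $k$-algebras $R_{j}=\cO/p^{1/p^{j}}$, whose colimit is $k$.
Call $\widetilde M\in\cF(\cO)$ \term{eventually constant} if, for some $j$,
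its image in $\Cyc(R_{j})$ is equivalent to the extension along
$k\to R_{j}$ of its image in $\Cyc(k)$. We prove the next lemma in
Section~\ref{sec:constant}.

\begin{lem}\label{lem:constant}
\begin{enumerate}
\item[(i)] The modules $M(\tilde g)$ are eventually constant.
\item[(ii)] Punctual $B$-modules are eventually constant. So is the cofiber
of any map, in either direction, between a punctual module and an
eventually constant one.
\end{enumerate}
\end{lem}

Call $M\in\cF(k)$ \term{liftable} if the sum of $M$ and finitely many
shifts of $Q$ is the reduction of an eventually constant object of
$\cF(\cO)$. Sums and shifts of liftable modules are liftable, and $\delta$
is liftable.

\begin{prop}\label{prop:stepQ}
If $M$ is liftable, then so is the cofiber of any map
$f\colon\Sigma^{i}Q\to M$.
\end{prop}

\begin{proof}
After shifting $M$ and adding shifts of $Q$ to it, we may assume that $i=0$
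and that $M$ is the reduction of an eventually constant $\widetilde M$.
Let $B_{j}$ be the $B$-module $B/z^{1/p^{j}}$. We have maps
$B_{j}\to B_{j+1}\to B_{k}$ under $B$, unique up to homotopy for reasons of
parity. The map $\colim B_{j}\to B_{k}$ becomes the equivalence
$\colim R_{j}\simeq k$ after tensoring with $\delta_{\cO}$. It therefore
becomes an equivalence after tensoring with the punctual module
$V=\Hom_{B}(\widetilde Q,\widetilde M)$.

So the class $f\in\pi_{0}(V\otimes_{B}B_{k})$ comes from
$\pi_{0}(V\otimes_{B}B_{j})$ for some $j$. Its image in
$\pi_{0}(V\otimes_{B}B_{j+1})$ is a map
\[
\tilde f\colon\widetilde Q\otimes_{B}B_{j+1}^{\vee}\to\widetilde M.
\]
The reduction of $B_{j}\to B_{j+1}$ is an endomorphism of
$B_{k}\oplus\Sigma B_{k}$. It is diagonal for reasons of parity. It is the
identity on the first summand, and on the second it is a positive power of
$z$, which is zero. Hence the reduction of $\tilde f$ is
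$(f,0)\colon Q\oplus\Sigma^{-1}Q\to M$. The cofiber of $\tilde f$ is
eventually constant and has reduction $\cofib(f)\oplus Q$.
\end{proof}

\begin{prop}\label{prop:stepD}
If $M$ is liftable and $D$ is a punctual $B_{k}$-module, then the cofiber
of any map $D\to M$ is liftable.
\end{prop}

\begin{proof}
The modules $D$ for which this holds for all liftable $M$ are closed under
extensions. So they include the triangulated subcategory $\cD$ generated by
$Q$. The module $Q\otimes_{B_{k}}\delta$ is a nonzero sum of shifts of
$\delta$, so every punctual module is a retract of an object of $\cD$. By
Thomason's theorem~\cite[Theorem~2.1]{Thomason}, $\cD$ contains every
punctual module whose class in the Grothendieck group of punctual modules
is zero.

We claim that $\delta$ generates this group. The homotopy groups of a
punctual module $D$ have finite total length. Suppose first that they are
concentrated in one parity. A nonzero element killed by $u$ and $t$ then
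extends to a map from a shift of $\delta$, because the obstruction has the
other parity. The cofiber has the same parity and smaller length, so $D$ is
an iterated extension of shifts of $\delta$. In general, choose a map to
$D$ from a finite sum of even shifts of $B_{k}/(u^{n},t^{n})$, for $n$
large, that is surjective on even homotopy groups. Its source is even and
its cofiber is odd. This proves the claim.

We can therefore choose a finite sum $E$ of shifts of $\delta$ with
$D\oplus E\in\cD$. The cofiber of $D\to M$ is also the cofiber of
$D\oplus E\to M\oplus E$, and $M\oplus E$ is liftable.
\end{proof}

\begin{prop}\label{prop:all}
Every Frobenius module over $k$ is liftable.
\end{prop}

\begin{proof}
Let $M$ be a Frobenius module. Its \term{punctured data} consist of the
modules $M[1/u]$ and $M[1/t]$, their identification after inverting $p=ut$,
and the Frobenius equivalence between them. The ring
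$\pi_{*}B_{k}[1/t]=W[t^{\pm1}]$ is a graded principal ideal domain. So
$M[1/t]$ is the sum of a free module and shifts of modules
$B_{k}[1/t]/p^{r}$. Transport this decomposition to $M[1/u]$ by Frobenius.
The identification after inverting $p$ involves only the free summands. In
each parity, these give two lattices in one $W[1/p]$-vector space. Choose a
basis $f_{i}$ of the lattices coming from $M[1/t]$ such that elements
$p^{-m_{i}}f_{i}$ form a basis of those coming from $M[1/u]$. The free
$B_{k}$-module on the elements $t^{-m_{i}}f_{i}$ has these same lattices.

It follows that $M$ has the same punctured data as a Frobenius module
$M_{0}$ that is the sum of a free one and shifts of modules $\one/p^{r}$.
Let $I_{n}$ be the fiber of $B_{k}\to B_{k}/(u^{n},t^{n})$, an object of
$\cF(k)$. Then
\[
\colim_{n}\Hom_{B_{k}}(M_{0}\otimes I_{n},M)\simeq
\Hom_{B_{k}}\bigl(M_{0},M[1/u]\times_{M[1/p]}M[1/t]\bigr).
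\]
So for large $n$ the equivalence of punctured data is induced by a module
map $M_{0}\otimes I_{n}\to M$. It is a map of Frobenius modules, because
the Frobenius structures are part of the punctured data, and its fiber is
punctual.

The module $M_{0}$ has an eventually constant lift $\widetilde M_{0}$ by
Lemma~\ref{lem:constant}(i). The fiber of
$\widetilde M_{0}\to\widetilde M_{0}/(u^{n},t^{n})$ lifts
$M_{0}\otimes I_{n}$, and it is eventually constant by
Lemma~\ref{lem:constant}(ii). Now apply Proposition~\ref{prop:stepD}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:lift}]
Apply Proposition~\ref{prop:all} to $P(U(X))$. We get a finite sum $T$ of
shifts of $T_{0}$, an object $\widetilde M$ of $\cF(\cO)$, and an integer
$j$, such that the image of $\widetilde M$ in $\Cyc(R_{j})$ is $THH$ of the
dualizable motive $N'=(U(X)\oplus T)_{R_{j}}$. Let $M_{n}$ be the image of
$\widetilde M$ in $\Cyc^{+}(\cO/p^{n})$. The map $\cO/p^{n}\to R_{j}$ has
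nilpotent kernel, so Theorem~\ref{main:ST} turns the compatible dualizable
pairs $(N',M_{n})$ into compatible dualizable motives $N_{n}$. Their
special fiber is $N'_{k}=U(X)\oplus T$.

Under the hypothesis on Hodge numbers, $P(U(X))$ is free by
Proposition~\ref{prop:BM}(ii). We can then take $\widetilde M=M(\tilde g)$
and $T=0$.
\end{proof}

\begin{rem}\label{rem:freedom}
In the last step, every matrix $\tilde g$ allowed in
Construction~\ref{cons:free} can be used. Each of the modules $M(\tilde g)$
is therefore the cyclotomic realization of a formal lift of $U(X)$.
\end{rem}

\section{A motive with vanishing $TP$ (Proof of
Lemma~\ref{lem:torsion})}\label{sec:torsion}

We start from a motive whose Hochschild homology is larger than its
periodic cyclic homology, and we apply a Schur functor that kills only the
smaller of the two. This use of idempotents is due to J.~Smith; see
\cite{HS}.

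Let $E$ be a supersingular elliptic curve over $k$, let $\theta\colon E\to
E'$ be its relative Frobenius, and let $C$ be the cofiber of
$\theta^{*}\colon U(E')\to U(E)$. We regard $HH_{*}(-/k)$ and $HP_{*}(-/k)$
as symmetric monoidal functors from dualizable motives to $\bZ/2$-graded
vector spaces. On an elliptic curve both have dimension $(2|2)$.

The map $\theta^{*}$ vanishes on $\Omega^{1}$, and by supersingularity on
$H^{1}$ of the structure sheaf. So on Hochschild homology it has rank
$(1|0)$, and $HH_{*}(C/k)$ has dimension $(3|3)$. On periodic cyclic
homology it preserves the unit, and by the Cartier isomorphism it is
nonzero on $HP_{1}=H^{1}_{\mathrm{dR}}$. So $HP_{*}(C/k)$ has dimension at
most $(2|2)$. For the cofiber $C/p$, the two dimensions are $(6|6)$ and at
most $(4|4)$.

Let $m=7$ if $p$ is odd and $m=9$ if $p=2$. Let $\lambda$ be the partition
with parts $\lambda_{i}=1+(m-i)(p-1)$ for $1\leq i\leq m$, and let $n$ be
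its size. The hook lengths in its first column are $1,1+p,\dots,1+(m-1)p$,
so $\lambda$ is a $p$-core: all its hook lengths are prime to $p$. The
normalized Young symmetrizer of $\lambda$ is therefore an idempotent
$\epsilon$ of $\bZ_{(p)}[\Sigma_{n}]$. The rank of $\epsilon$ on
$(k^{a|b})^{\otimes n}$ equals its rank on $(\bQ^{a|b})^{\otimes n}$, and
by Berele--Regev~\cite{BR} this is nonzero exactly when
$\lambda_{a+1}\leq b$. We have $\lambda_{5}\geq5$ and $\lambda_{7}\leq6$.

The motive $(C/p)^{\otimes n}$ is killed by $p^{2}$, so $\epsilon$ acts on
it. Let $T_{0}$ be the corresponding summand. Then $HH(T_{0}/k)\neq0$ and
$HP(T_{0}/k)=0$. By Proposition~\ref{prop:BM}(i), the module $Q=P(T_{0})$
is nonzero and $Q[1/t]=0$. The Frobenius structure gives $Q[1/u]=0$.

By Proposition~\ref{prop:BM}(ii), $P(C)$ is the cofiber of a map of finite
free $B_{k}$-modules. Since $\pi_{*}B\to\pi_{*}B_{k}$ is surjective, $P(C)$
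is the reduction of a perfect $B$-module $\widetilde C$. The summand
$\widetilde Q$ of $(\widetilde C/p)^{\otimes n}$ cut out by $\epsilon$ has
reduction $Q$, and it is punctual by Proposition~\ref{prop:nak}. \qed

\section{Constancy near the special fiber (Proof of
Lemma~\ref{lem:constant})}\label{sec:constant}

Part (i) is Dwork's contraction argument, and it is a simple relative of
the isotriviality theorem of Fargues--Fontaine~\cite{FF}. Part (ii) follows
from the continuity of $TC/p$.

\begin{proof}[Proof of Lemma~\ref{lem:constant}(i)]
The ring $R_{j}\cong k[z^{1/p^{\infty}}]/(z^{1/p^{j}})$ is quasiregular
semiperfect. By~\cite[\S\S7--8]{BMS}, the ring
$A_{j}=\pi_{0}TC^{-}(R_{j})$ is $p$-complete and $p$-torsion free, and
\[
\pi_{*}TC^{-}(R_{j})\subset\pi_{*}TP(R_{j})=A_{j}[t^{\pm1}],
\]
with equality in degrees $\leq0$. Here $t$ denotes the class coming from
$B_{k}$ along $k\to R_{j}$. The subring contains $pt^{-1}$, and $\varphi$
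extends to $A_{j}[1/p][t^{\pm1}]$ with $\varphi(t)=pt$. The two maps
$W\to A_{j}$, through $B_{k}$ and through $B$, agree because they lift the
same map $k\to R_{j}$.

The element $z^{1/p^{j}}$ vanishes in $\pi_{0}THH(R_{j})$, so it is
divisible by $t$ in $\pi_{*}TC^{-}(R_{j})$. Applying $\varphi$, we find
that $z^{1/p^{j-1}}\in pA_{j}$. Put $y=z^{1/p^{r}}$, where
$\tilde g\equiv g$ modulo $y$. For $j>r$ we get $y\in p^{b}A_{j}$ with
$b=p^{j-1-r}$.

The generator of $\pi_{-2}B$ maps to $vt$ for a unit $v$ of $A_{j}$.
Comparing the two formulas for Frobenius gives
\[
\varphi(v)/v=\varphi(\xi)/p=1-z^{p}/p\equiv1\pmod{yA_{j}}.
\]
Let $G=(g_{il}t^{m_{i}-m_{l}})$ be the Frobenius matrix of the constant
module over $R_{j}$. In the basis $v^{m_{i}}e_{i}$, the image of
$M(\tilde g)$ in $\cF(R_{j})$ has Frobenius matrix
\[
G'=\bigl(\tilde g_{il}\,(\varphi(v)/v)^{m_{l}}\,t^{m_{i}-m_{l}}\bigr)
\equiv G\pmod y.
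\]
We need an invertible matrix $h$ over $\pi_{*}TC^{-}(R_{j})$ with
$hG'=G\varphi(h)$.

Put $h_{0}=1$ and $h_{n+1}=G\varphi(h_{n})G'^{-1}$, and let $c$ be the
maximum of the $|m_{i}-m_{l}|$. The entries of these matrices involve only
powers $t^{d}$ with $|d|\leq c$, so an application of $\varphi$ loses at
most $c$ powers of $p$. Since $h_{1}-h_{0}$ is divisible by $y$, the
difference $h_{n+1}-h_{n}$ is divisible by $y^{p^{n}}p^{-cn}$, and hence by
$p^{bp^{n}-cn}$. Choose $j$ with $b\geq2c+2$. Then the exponent is at least
$c+1+n$. So the $h_{n}$ converge to a solution $h$ with $h\equiv1$ modulo
$p^{c+1}$. The entries of $h-1$ lie in $p\,\pi_{*}TC^{-}(R_{j})$, so $h$ is
invertible over $\pi_{*}TC^{-}(R_{j})$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:constant}(ii)]
Let $\cC$ be the colimit of the categories of dualizable objects of
$\Cyc(R_{j})$. Reduction is a functor $\rho$ from $\cC$ to the dualizable
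objects of $\Cyc(k)$, and extension of scalars is a section $s$ of $\rho$.
An object is eventually constant exactly when its image in $\cC$ lies in
the essential image of $s$.

Mapping spectra between dualizable objects are computed by $TC$, and
$\colim THH(R_{j})=THH(k)$. By Theorem~\ref{thm:quoted}(ii), $\rho$ is an
equivalence on mapping spectra modulo $p$. It is therefore an equivalence
on $\Hom(Y,Y')$ whenever $Y$ or $Y'$ is killed by a power of $p$.

The image $Y$ of a punctual module is killed by a power of $p$, since $t$
acts nilpotently on it and divides $p$ in $\pi_{*}TC^{-}(R_{j})$. So the
identity of $\rho Y=\rho s\rho Y$ lifts to an equivalence
$Y\simeq s\rho Y$. For the same reason, a map between $s\rho Y$ and any
object in the image of $s$ is $s$ of its reduction. Its cofiber is then in
the image of $s$.
\end{proof}

\section{Ordinary varieties (Proof of Corollary~\ref{cor:ordinary})}

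Let $k$ be algebraically closed, so that $TC(k)=\bZ_{p}$. By
\cite[\S7]{BK}, the variety $X$ is ordinary if and only if the maps
\[
H^{s}_{\text{\rm\'et}}(X,\Omega^{i}_{\log})\otimes_{\bF_{p}}k\to
H^{s}(X,\Omega^{i})
\]
are all isomorphisms. Consider the evaluation map of cyclotomic modules
\[
TC(X)\otimes_{\bZ_{p}}THH(k)\to THH(X).
\]
Both sides are bounded below, so we can test whether it is an equivalence
after extending scalars along $THH(k)\to k$. There it becomes
\[
TC(X)/p\otimes_{\bF_{p}}k\to HH(X/k).
\]
The \'etale homotopy sheaves of $TC/p$ on $X$ are the sheaves
$\Omega^{i}_{\log}$~\cite{GH}, and they map by the inclusion to the
homotopy sheaves $\Omega^{i}$ of $HH$. Comparing descent spectral
sequences, we see that the map is an equivalence.

In particular, the $p$-complete complex $TC(X)$ is finite modulo $p$, and
so it is a finite sum of shifts of $\bZ_{p}$ and of groups $\bZ/p^{r}$.
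Thus $THH(X)\simeq THH(k)\otimes V$ as a cyclotomic module, where $V$ is a
finite wedge of spheres and Moore spectra. The modules
$THH(W_{n}(k))\otimes V$ form a compatible system of dualizable lifts, and
Theorem~\ref{main:ST} turns them into the required motives. \qed

\end{document}
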